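\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{stmt}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sp}{Sp}

\def \ZZ {\mathbb{Z}}
\def \CC {\mathbb{C}}
\def \FF {\mathbb{F}}
\def \XX {\mathcal{X}}
\def \DD {\mathcal{D}}
\def \MM {\mathcal{M}}
\def \so {\mathfrak{so}}

\begin{document}

\subjclass[2020]{20G05, 22E46, 14L24, 14M15}
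\title{On existence of tensor invariants of odd spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n$ we determine which tensor products of irreducible $\Spin_{2n+1}$-modules contain a nonzero invariant. The answer consists of the Horn inequalities and, when all weights are integral and their total size is odd, of a second, inhomogeneous system of Horn inequalities. In all other cases saturation holds with factor one. As a consequence, nonvanishing of tensor product multiplicities in type $B$ can be decided in polynomial time.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected semisimple complex algebraic group and let $V(\lambda)$ be its irreducible module with highest weight $\lambda$. Recall that the tuples $(\lambda^1,\dots,\lambda^s)$ with
\begin{equation}\label{inv}
\left( V(\lambda^1)\otimes\dots\otimes V(\lambda^s)\right)^G\neq\{0\}
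\end{equation}
form a semigroup. The convex cone spanned by this semigroup is described by Schubert calculus, and the sum of the weights must lie in the root lattice. These two conditions do not always suffice. For $\SO_3$ they do: three integral weights satisfy \eqref{inv} exactly when they satisfy the triangle inequalities. For $\SO_5$ the triple $(2\varpi_1,2\varpi_1,2\varpi_1)$ satisfies \eqref{inv}, while $(\varpi_1,\varpi_1,\varpi_1)$ does not, because an invariant of odd degree has to involve the determinant of five vectors. In this article we find all the restrictions which the determinant imposes, in every rank, and show that there are no others.

Existence of tensor invariants governs stability of diagonal actions. For this purpose Anisimov \cite{An} found the tensor powers in which every module over a simple simply connected group has an invariant. For arbitrary tuples of weights a full answer is available for few groups. For $\SL_n$ it is given by the theorems of Klyachko \cite{Kl} and of Knutson and Tao \cite{KT}, see also \cite{DW}, and for triples of weights of $\Spin_{2n}$ it has recently been obtained in \cite{OAI}. In these cases the two conditions above are sufficient, and one says that \textit{saturation} holds. Kapovich and Millson \cite{KM} calculated the semigroups of triples for $\Spin_5=\Sp_4$ and $\mathrm{G}_2$, where saturation fails. For odd orthogonal groups of arbitrary rank the known results produce an invariant after the weights are doubled. They are due to Belkale and Kumar \cite{BK}, Sam \cite{Sam}, and Hong and Shen \cite{HS}. Min \cite{Min} proved saturation for triples of partitions of even total size in the stable range, where the rank is large compared with their lengths.

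We now state the results. From here on $G=\Spin_{2n+1}$ with $n\geq1$, $N=2n+1$, and $V=\CC^N$ is the standard module. A dominant weight is a sequence $\lambda=(\lambda_1\geq\dots\geq\lambda_n\geq0)$. It is called \textit{integral} if all $\lambda_i\in\ZZ$ and \textit{spinorial} if all $\lambda_i\in\frac12+\ZZ$. We write $|\lambda|=\sum\lambda_i$.

\begin{definition}
For a dominant weight $\lambda$ put
\[
\hat\lambda=(\lambda_1,\dots,\lambda_n,0,-\lambda_n,\dots,-\lambda_1).
\]
If $\lambda$ is integral, let $\check\lambda$ be obtained from $\hat\lambda$ by subtracting $1$ from every positive entry. A tuple of integral weights is called \textit{even} or \textit{odd} according to the parity of $\sum_a|\lambda^a|$.
\end{definition}

\begin{definition}
For a complete flag $F$ in $V$ and a set $I=\{i_1<\dots<i_r\}\subseteq\{1,\dots,N\}$ let $\Omega_I(F)$ be the variety of $r$-dimensional subspaces $Y$ with $\dim (Y\cap F_{i_k})\geq k$ for all $k$. A tuple $(I_1,\dots,I_s)$ of $r$-element sets, $1\leq r\leq N$, is a \textit{Horn tuple of rank $r$} if the product of the cohomology classes of the varieties $\Omega_{I_a}$ is nonzero.
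\end{definition}

\begin{thm}\label{main}
Dominant weights $\lambda^1,\dots,\lambda^s$ of $\Spin_{2n+1}$ satisfy \eqref{inv} if and only if the following conditions hold.
\begin{enumerate}
\item[(i)] The number of spinorial weights among them is even.
\item[(ii)] For every Horn tuple $(I_1,\dots,I_s)$ we have
\[
\sum_{a=1}^s\sum_{i\in I_a}\hat\lambda^a_i\leq0.
\]
\item[(iii)] If all the weights are integral and the tuple is odd, then for every Horn tuple $(I_1,\dots,I_s)$ of rank $r$ we have
\[
\sum_{a=1}^s\sum_{i\in I_a}\check\lambda^a_i\leq-r.
\]
\end{enumerate}
\end{thm}

Condition (i) says that the sum of the weights lies in the root lattice. Condition (ii) is the description of the cone found in \cite{BK}. Thus (iii) accounts for all failures of saturation. For $r=N$ it says that the weights have at least $N$ nonzero coordinates in total, which is the restriction seen above for $\SO_5$. The inequalities of smaller rank are needed too. For instance, the triple $(4,2,0)$, $(2,2,0)$, $(2,2,1)$ of weights of $\Spin_7$ lies in the cone and has seven nonzero coordinates, but it violates (iii) for $I_1=\{1,\dots,6\}$ and $I_2=I_3=\{2,\dots,7\}$.

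The first consequence is a saturation theorem with factor one. Its case of three integral weights and large $n$ is the theorem of \cite{Min}.

\begin{cor}\label{saturation}
Let $\lambda^1+\dots+\lambda^s$ lie in the root lattice. Suppose that either some $\lambda^a$ is spinorial, or all of them are integral and the tuple is even. If $(k\lambda^1,\dots,k\lambda^s)$ satisfies \eqref{inv} for some $k\geq1$, then so does $(\lambda^1,\dots,\lambda^s)$.
\end{cor}

In \cite{MN} a polynomial-time test for nonvanishing of tensor product multiplicities of classical groups was derived from a positivity conjecture of De Loera and McAllister \cite{DM}. In type $B$ Theorem~\ref{main} gives a different test, which is unconditional.

\begin{cor}\label{algorithm}
For $s=3$, property \eqref{inv} can be decided in time polynomial in $n$ and in the binary length of the weights.
\end{cor}

Among the classical groups only the symplectic ones are now left. We do not determine their semigroups, but the spinorial case of Theorem~\ref{main} has the following consequence for them.

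\begin{cor}\label{symplectic}
Let $\lambda,\mu,\nu$ be dominant weights of $\Sp_{2n}$ such that $V(k\lambda)\otimes V(k\mu)\otimes V(k\nu)$ has a nonzero invariant for some $k\geq1$. Then there is a dominant weight $\mu'$ with $\mu-\mu'\in\{0,1\}^n$ such that $V(\lambda)\otimes V(\mu')\otimes V(\nu)$ has a nonzero invariant.
\end{cor}

Let us outline the proof of Theorem~\ref{main}. Skew Howe duality relates \eqref{inv} to the intersection $H$ of two Lagrangian subspaces. One of them depends on $s$ flags in $V$, and the other on a point of a spinor variety (Section~\ref{sec:lagr}). If the flags are generic and not required to be isotropic, the inequalities force $H=0$ (Section~\ref{sec:generic}). We then take the osculating flags of a rational normal curve, which are isotropic. For them we do not claim that $H=0$. We prove that $H$ carries a bilinear form with values in pseudodifferential operators which behaves like a form of rank one. A leading coefficient of its discriminant is therefore a square, and the square root gives the required invariant (Section~\ref{sec:construction}).

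The induction in Section~\ref{sec:generic} is modelled on an argument of Schofield \cite{Sch}, which underlies the quiver proofs in \cite{DW} and \cite{Sam}. Osculating flags were used to compare isotropic and general flags by Sottile \cite{So}. The deformation in Section~\ref{sec:construction} is akin to the squared eigenfunction flows of soliton theory, see \cite{Oe}.

\section{Tensor invariants and Lagrangian intersections}\label{sec:lagr}

\subsection{Auxiliary facts about spinors}

An \textit{orthogonal space} is a complex vector space with a nondegenerate symmetric bilinear form. Isotropic subspaces of half the dimension are called \textit{Lagrangian}. Let $W$ be an orthogonal space of even dimension, and let $S$ be its spin module, with its invariant pairing $\langle\ ,\ \rangle$. A Lagrangian subspace $A$ determines a pure spinor $s_A\in S$ up to a scalar. We use the following facts from \cite{Ch}.

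The Lagrangian subspaces form two connected families. Two of them, $A$ and $L$, belong to the same family if and only if $A\cap L$ has even codimension in $A$. If $u_1,\dots,u_h$ is a basis of $A\cap L$, then there is a constant $\kappa\neq0$ such that
\begin{equation}\label{pure}
\langle s_A,\ w_1\cdots w_h\, s_L\rangle=\kappa\det\big((w_i,u_j)\big)\qquad\text{for all }w_1,\dots,w_h\in W.
\end{equation}
Moreover, $\langle s_A,s_L\rangle\neq0$ if and only if $A\cap L=0$. If a torus preserves $L$, then the weight of $s_L$ is half the sum of the weights of $L$.

We also need the following part of skew duality.

\begin{thm}[\cite{Howe}, \cite{Has}]\label{duality}
Let $U$ be an orthogonal space of dimension at least $3$. As a module over $G\times\Spin(U)$, the spin module of $V\otimes U$ is a multiplicity-free sum of irreducible modules $V(\lambda)\otimes U(\chi)$, and in this sum the highest weight $\chi$ determines $\lambda$. If $\dim U$ is even, the summands with $\lambda=0$ are the two with $\chi=(N/2,\dots,N/2,\pm N/2)$.
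\end{thm}

\subsection{Weighted spaces}\label{sec:weighted}

Fix weights $\lambda^1,\dots,\lambda^s$ satisfying (i). For each $a$ choose an integer $M_a\geq\max(5,2\lambda^a_1)$ of the same parity as $2\lambda^a_1$. Let $U_a$ be the orthogonal space with basis
\[
e^a_x,\qquad x=-\tfrac{M_a-1}2,\ -\tfrac{M_a-3}2,\ \dots,\ \tfrac{M_a-1}2,\qquad (e^a_x,e^a_y)=\delta_{x+y,0}.
\]
The indices $x$ are integers exactly when $\lambda^a$ is spinorial. So an index $x$ can equal an entry of $\hat\lambda^a$ only if $\lambda^a$ is spinorial and $x=0$. The orthogonal sum $U=\bigoplus U_a$ has even dimension $2m$. The component of a vector or tensor in $U_a$ will be marked by the subscript $a$. Let $E$ be the span of all $e^a_x$ with $x<0$. Let $B\subset\prod\Spin(U_a)$ be the Borel subgroup which preserves the subspaces $\langle e^a_y\mid y\leq x\rangle$.

Choose one family $\XX$ of Lagrangian subspaces $K\subset U$. If some weight is spinorial, the choice is arbitrary. Otherwise $E$ is Lagrangian, and we take the family with
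\[
\dim(K\cap E)\equiv\textstyle\sum_a|\lambda^a|\pmod 2.
\]
Then for generic $K\in\XX$ the space $K\cap E$ is zero if the tuple is even, and is a line if it is odd.

\begin{definition}
A \textit{weighted space} is a vector space $Y$ of dimension $r\leq N$ endowed, for each $a$, with a complete flag $F^a$ and a sequence of weights $c^a_1\geq\dots\geq c^a_r$ taken from the entries of $\hat\lambda^a$. Its \textit{degree} is $\deg Y=\sum_{a,i}c^a_i$. We denote by $Y_a^{>x}$ the member of $F^a$ of dimension $\#\{i\mid c^a_i>x\}$.
\end{definition}

A subspace $Y_1\subseteq Y$ is a weighted space too. It has the induced flags, and the weights $c^a_i$ for those $i$ for which $Y_1\cap F^a_i\neq Y_1\cap F^a_{i-1}$. Given any $s$ flags in $V$, we regard $V$ as a weighted space with weights $\hat\lambda^a$.

For a weighted space $Y$ and $K\in\XX$ put
\[
L(Y)=\bigoplus_{a,x}Y_a^{>x}\otimes e^a_x\subseteq Y\otimes U,\qquad H(Y)=L(Y)\cap(Y\otimes K).
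\]
Then $H(Y_1)=H(Y)\cap(Y_1\otimes U)$ for $Y_1\subseteq Y$. Let $H^*(Y)\subseteq\Hom(Y,U)$ be the annihilator of $L(Y)+Y\otimes K$. It consists of the maps $u\colon Y\to K$ such that $u(Y_a^{>x})\perp e^a_x$ for all $a,x$. A weight $c^a_i$ exceeds $M_a/2+c_i^a$ of the indices $x$, except that the zero weight exceeds $(M_a-1)/2$ of them if $M_a$ is odd. Hence
\begin{equation}\label{index}
\dim H(Y)-\dim H^*(Y)=\dim L(Y)-m\dim Y\leq\deg Y.
\end{equation}

For odd tuples we need a second pair of spaces. The vector $b=\sum_a e^a_{-1/2}$ has a dense $B$-orbit in $E$, and $B$ preserves $L(Y)$. So a generic $K\in\XX$ is $B$-conjugate to one with $K\cap E=\CC b$. We call such $K$ \textit{normalised}. Let $U'$ be the span of the $e^a_x$ with $x\neq1/2$. Its orthogonal complement is spanned by the $s$ vectors $e^a_{-1/2}$ and meets a normalised $K$ in $\CC b$. Therefore $K'=K\cap U'$ has dimension $m-s+1$, and its annihilator in $(U')^*$ is $K/\CC b$. Put
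\[
H'(Y)=H(Y)\cap(Y\otimes U').
\]
Let $H'^*(Y)$ be the space of maps $u\colon Y\to K/\CC b$ such that $u(Y_a^{>x})\perp e^a_x$ for all $a$ and all $x\neq1/2$. It is the annihilator of $\big(L(Y)\cap(Y\otimes U')\big)+Y\otimes K'$. Counting dimensions in $Y\otimes U'$ we get
\begin{equation}\label{index2}
\dim H'(Y)-\dim H'^*(Y)=\deg Y-\#\{(a,i)\mid c^a_i>0\}+\dim Y=:\deg' Y.
\end{equation}

\begin{remark}\label{horn}
If $Y\subseteq V$ lies in $\bigcap\Omega_{I_a}(F^a)$, then
\[
\deg Y\geq\sum_a\sum_{i\in I_a}\hat\lambda^a_i,\qquad \deg'Y\geq r+\sum_a\sum_{i\in I_a}\check\lambda^a_i,
\]
with equalities if $Y$ lies in the open Schubert cells. For a Horn tuple the intersection is nonempty for all flags. For any other tuple it is empty for generic flags. Thus (ii) and (iii) say that for generic flags all subspaces $Y\subseteq V$ have $\deg Y\leq0$ and $\deg'Y\leq0$ respectively.
\end{remark}

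\subsection{Isotropic flags. Necessity of the conditions}\label{sec:isotropic}

Suppose that the flags in $V$ are \textit{isotropic}, that is, $(F^a_i)^\perp=F^a_{N-i}$. Then $L(V)$ is isotropic in $V\otimes U$. Its orthogonal complement is obtained by adding $F^a_{n+1}\otimes e^a_0$ for every spinorial $\lambda^a$. We fix a Lagrangian subspace $L\supseteq L(V)$ such that
\begin{equation}\label{parity}
\dim\big(L\cap(V\otimes K)\big)\ \text{ is even for all }K\in\XX.
\end{equation}
If there are spinorial weights, this is possible because $L$ can be taken in either family. If all weights are integral, then $L=L(V)$, and $L\cap(V\otimes E)$ has codimension $\sum|\lambda^a|$ in $L$. Since $N$ is odd, every Lagrangian subspace $K\subset U$ then satisfies
\begin{equation}\label{parity2}
\dim\big(L\cap(V\otimes K)\big)\equiv\textstyle\sum_a|\lambda^a|+\dim(K\cap E)\pmod2,
\end{equation}
and \eqref{parity} follows from the choice of $\XX$.

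Let $S$ be the spin module of $V\otimes U$. As a module over $\prod_a(G\times\Spin(U_a))$ it is a sum of copies of the tensor product of the spin modules of the spaces $V\otimes U_a$. The group $B$ and the Borel subgroups of the flags $F^a$ act trivially on $L(V)^\perp/L(V)$, so they preserve $L$. Thus $s_L$ is a highest weight vector. Its weight for the $a$-th copy of $G$ is $\lambda^a$, because the weights $\pm\varepsilon_i$ of this copy occur in $L$ with multiplicities $M_a/2\pm\lambda^a_i$. Denote by $\chi$ the $B$-weight of $s_L$.

The spinors $s_{V\otimes K}$, $K\in\XX$, are fixed by the diagonal subgroup $G$. They form the orbit of highest weight vectors in an irreducible $\Spin(U)$-submodule $\MM\subseteq S^G$.

\begin{lemma}\label{criterion}
If $\MM^*$ contains a $B$-eigenvector of weight $\chi$, then \eqref{inv} holds.
\end{lemma}
\begin{proof}
The module $S$ is self-dual, so $S^G$ contains such an eigenvector. By Theorem~\ref{duality}, applied to every $U_a$, the $B$-eigenvectors of weight $\chi$ in $S$ span a sum of copies of $V(\lambda^1)\otimes\dots\otimes V(\lambda^s)$.
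\end{proof}

\begin{stmt}\label{necessity}
Property \eqref{inv} implies \textup{(i)}, \textup{(ii)} and \textup{(iii)}.
\end{stmt}
\begin{proof}
Condition (i) comes from the centre of $G$. Condition (ii) is well known \cite{BK}: by the moment map an invariant yields Hermitian matrices with spectra $\hat\lambda^a$ and zero sum, and such spectra satisfy the Horn inequalities \cite{Kl}.

Let the tuple be odd. As the isotropic flags vary, the vectors $s_L$ span a copy of $\bigotimes V(\lambda^a)$ in $S$. By \eqref{inv} one of them pairs nontrivially with $S^G$. By Theorem~\ref{duality} the space $S^G$ is spanned by the spinors $s_{V\otimes K}$, with $K$ running over both families. Hence $L\cap(V\otimes K)=0$ for some flags and some $K$, and $K\in\XX$ by \eqref{parity2}. We may take $K$ generic, and then normalised. For every $Y\subseteq V$ we have $H'(Y)\subseteq H(V)=0$, so $\deg'Y\leq0$ by \eqref{index2}. Now (iii) follows from Remark~\ref{horn}.
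\end{proof}

\section{Flags in general position}\label{sec:generic}

In this section flags are not required to be isotropic. A subspace $W\subseteq U$ is called \textit{null} if its projection to every $U_a$ is isotropic. A tensor $v\in Y\otimes U$ is called null if its image as a map $Y^*\to U$ is null.

\subsection{An auxiliary statement about symmetric tensors}

Call $Z\in U\otimes U$ \textit{negative} if for every $a$ the coefficient of $e^a_x\otimes e^a_y$ in $Z$ vanishes whenever $x+y\geq0$.

\begin{lemma}\label{Z}
Let $K$ be a generic member of either family of Lagrangian subspaces of $U$. Let $Z\in K\otimes K$ be a nonzero symmetric negative tensor whose image $W$ is null. Then all $M_a$ are even and $W\cap E\neq0$.
\end{lemma}
\begin{proof}
Let $r=\dim W$. Write $Z=jj^t$, where $j=(j_a)\colon\CC^r\to U$ is injective. The map $j$ is unique up to the orthogonal group $\mathrm{O}_r$. We bound the dimension of the set of possible $j_a$. For the moment the index $a$ is omitted from $M_a$ and $e^a_x$.

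The image of $j_a$ has an echelon basis $f_1,\dots,f_q$, where $f_k=e_{x_k}+(\text{terms with smaller indices})$ and the $x_k$ are distinct. Since the image is isotropic, $x_k+x_l\neq0$ for all $k,l$. Number the vectors so that $|x_1|<\dots<|x_q|$. Let $\sigma_k$ be the sign of $x_k$, and put
\[
t=\#\{k\leq l\mid x_k+x_l>0\}=\sum_{\sigma_k=1}k.
\]
Fix $x_1,\dots,x_q$. The corresponding Schubert cell of the ordinary Grassmannian has dimension $\sum x_k+qM/2-q^2/2$. The equation $(f_k,f_l)=0$ is automatic if $x_k+x_l<0$, and otherwise it determines the coefficient of $e_{-x_k}$ in $f_l$. So the isotropic Schubert cell has codimension $t$ in the ordinary one.

Given the image, $j_a$ is a $q\times r$ matrix of rank $q$. Negativity of $Z$ says that its rows $k$ and $l$ are orthogonal whenever $x_k+x_l>0$. These are $t$ independent equations, because taking the Gram matrix is a submersion on matrices of full rank. Thus the maps $j_a$ form a set of dimension at most
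\begin{equation}\label{count}
\frac{qM}2+q(r-q)+\Big(\sum_kx_k+\frac{q^2}2-2t\Big).
\end{equation}
Put $g_k=|x_k|-k+\frac12$ if $M$ is even and $g_k=|x_k|-k$ if $M$ is odd. Then $0\leq g_1\leq\dots\leq g_q\leq\lfloor M/2\rfloor-q$. As $q^2/2=\sum(k-\frac12)$, the last bracket in \eqref{count} equals
\[
\sum\sigma_kg_k-\#\{k\mid\sigma_k=1\}\quad(M\text{ even}),\qquad \sum\sigma_kg_k-q/2\quad(M\text{ odd}).
\]
For any $k$, the rows $l$ with $x_l\geq|x_k|$ are orthogonal to the rows $l$ with $x_l>-|x_k|$. The dimensions of two mutually orthogonal subspaces of $\CC^r$ add up to at most $r$, and this gives $\sigma_k+\dots+\sigma_q\leq r-q$. By Abel summation, $\sum\sigma_kg_k\leq(\lfloor M/2\rfloor-q)(r-q)$. Hence \eqref{count} is at most $rM_a/2-\ell_a$, where
\[
\ell_a=\#\{k\mid\sigma_k=1\}\quad(M_a\text{ even}),\qquad \ell_a=r/2\quad(M_a\text{ odd}).
\]

So the tensors $Z$ with given discrete data form a set of dimension at most $rm-\sum\ell_a-r(r-1)/2$. The condition $K\supseteq W$ has codimension $rm-r(r+1)/2$. Therefore, for generic $K$, those of them which lie in $K\otimes K$ form a set of dimension at most $r-\sum\ell_a$. This set is stable under scaling, so $\sum\ell_a<r$ if it is nonempty. The number of odd $M_a$ is even, hence it must be zero. Finally, $\ell_a$ is the rank of the projection $W\to U_a/(E\cap U_a)$, and so $W\cap E\neq0$.
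\end{proof}

\subsection{Vanishing of $H(V)$}

A weighted space is called \textit{good} if all its subspaces have $\deg\leq0$ and, when the tuple of weights is odd, also $\deg'\leq0$. For fixed weights this is an open condition on the flags. Subspaces of good spaces are good.

\begin{stmt}\label{vanishing}
Let $K\in\XX$ be generic. If $Y$ is a good weighted space with generic flags, then $H(Y)=0$.
\end{stmt}
\begin{proof}
\textit{Step 1: choice of $K$.} For odd tuples we take $K$ generic among the normalised subspaces. In this case $K_0=K'/\CC b$ is a Lagrangian subspace of $U_0=U'/(U')^\perp$, and it meets the image of $E$ trivially. The map $K\mapsto K_0$ commutes with the group $\SO(U_0)$, which acts on the span of the $e^a_x$ with $|x|>1/2$. So $K_0$ is generic in its family. Shifting these indices $x$ by one towards zero does not change the signs of the sums $x+y$. Thus Lemma~\ref{Z} applies both to $K$ and to $K_0$.

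There are finitely many possible collections of weights $(c^a_i)$. For each of them we may assume that, for generic flags, $\dim H(Y)$ takes the least value which it takes for any flags and any member of $\XX$. We assume the same for $\dim H'(Y)$ and the normalised members of $\XX$. Let $O$ be the open set of tuples of flags on $Y$ for which these least values are attained and $Y$ is good.

\textit{Step 2: contraction of $H$ with $H^*$.} Let the flags belong to $O$, and let $v\in H(Y)$ and $u\in H^*(Y)$. Put $Z=(u\otimes\Id)v\in K\otimes K$. The coefficient of $e^a_x$ in $v$ lies in $Y_a^{>y}$ for all $y\leq x$, so its image under $u$ is orthogonal to these $e^a_y$. Hence $Z$ is negative.

Near our point the spaces $H(Y)$ form a vector bundle, so $v$ extends along every first order deformation of the flags and of $K$. Move the $a$-th flag by $X\in\End(Y)$. We obtain $\dot v\in Y\otimes K$ with $\dot v-Xv_a\in L(Y)$. Pairing with $u$ gives $\langle u_a,Xv_a\rangle=0$. As $X$ is arbitrary,
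\begin{equation}\label{orth}
\text{the images of $u_a$ and $v_a$ in $U_a$ are orthogonal.}
\end{equation}
Now move $K$ by $X\in\so(U)$. We obtain $\dot v\in L(Y)$ with $\dot v-Xv\in Y\otimes K$, whence $\langle u,Xv\rangle=0$. This means that $Z$ is symmetric. Its image then lies in the images of both $u$ and $v$, so it is null by \eqref{orth}.

By Lemma~\ref{Z} either $Z=0$, or the tuple is odd and $b\in u(Y)$. In the second case \eqref{orth} shows that $v\in H'(Y)$.

\textit{Step 3: contraction of $H'$ with $H'^*$.} Let the tuple be odd, let the flags belong to $O$, and let $v\in H'(Y)$ and $u\in H'^*(Y)$. We claim that the tensor $Z=(u\otimes\Id)v\in(K/\CC b)\otimes K'$ is zero. As in Step 2, property \eqref{orth} holds, and the coefficient of $e^a_y\otimes e^a_x$ in $Z$ vanishes when $x+y\geq0$ and $y\neq-1/2$. Lift $u$ to a map $\tilde u\colon Y\to K$ and move $K$ by elements $X\in\so(U)$ with $Xb=0$. Now $\dot v$ lies in $L(Y)\cap(Y\otimes U')$, and we get $\langle\tilde u,Xv\rangle=0$. So the class $\bar Z$ of $Z$ in $(K/\CC b)^{\otimes2}$ is symmetric. Thus $\bar Z\in K_0\otimes K_0$ is symmetric and negative, and its image is null. Lemma~\ref{Z} for $K_0$ gives $\bar Z=0$.

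Therefore $Z=f\otimes b$ with $f\in K/\CC b$. The coefficients of $e^a_y\otimes e^a_{-1/2}$ with $y>0$ vanish, so $f$ is represented by a vector of $K\cap E=\CC b$. Hence $Z=0$.

\textit{Step 4: induction on $\dim Y$.} Let the tuple be odd, and suppose that $H'(Y)\neq0$ on $O$. Take a point of $O$. By \eqref{index2} there is a nonzero $u\in H'^*(Y)$. Put $Y_1=\ker u\neq Y$. Move the $s$ flags by independent generic elements of $\GL(Y_1)$, extended by the identity on a complement of $Y_1$. The new flags still belong to $O$, the map $u$ still belongs to $H'^*(Y)$, and the induced flags on $Y_1$ are generic. By induction $H(Y_1)=0$. On the other hand, Step 3 shows that $H'(Y)\subseteq Y_1\otimes U$, so $H'(Y)\subseteq H(Y_1)$. This contradiction proves that $H'(Y)=0$ on $O$.

Now for an arbitrary tuple Step 2 gives $(u\otimes\Id)v=0$ for all $u\in H^*(Y)$ and $v\in H(Y)$. The argument of the previous paragraph, with \eqref{index} in place of \eqref{index2}, shows that $H(Y)=0$ on $O$.
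\end{proof}

\subsection{Passage to osculating flags}

Identify $V$ with $\CC[p]/(p^N)$ equipped with the form
\[
(f,g)=\Res_{p=0}\ p^{-N}f(p)g(-p)\,dp,
\]
which is symmetric because $N$ is odd. Fix distinct numbers $z_1,\dots,z_s$ and consider the flags
\begin{equation}\label{osc}
F^a_i=e^{z_ap}\langle1,p,\dots,p^{i-1}\rangle .
\end{equation}
They are isotropic, and they osculate the rational normal curve $z\mapsto e^{zp}$.

\begin{thm}[{\cite[Theorem 2.3]{EH}}]\label{EHthm}
Schubert varieties of a Grassmannian taken with respect to the osculating flags at distinct points of a rational normal curve intersect properly: the intersection is empty or has the expected dimension.
\end{thm}

\begin{stmt}\label{nonull}
Assume \textup{(i)}, \textup{(ii)} and \textup{(iii)}. For the flags \eqref{osc} and generic $K\in\XX$, the space $H(V)$ contains no nonzero null tensor.
\end{stmt}
\begin{proof}
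Let $\mathcal F$ be the variety of $s$-tuples of flags in $V$ and let $F^\circ\in\mathcal F$ be the point \eqref{osc}. For $r$-element sets $I_1,\dots,I_s$ let $\mathcal Y$ be the smooth variety of pairs $(F,Y)$ such that $Y$ lies in the open cell of every $\Omega_{I_a}(F^a)$. By Theorem~\ref{EHthm} the fibre of $\mathcal Y\to\mathcal F$ over $F^\circ$ is empty or has dimension $\dim\mathcal Y-\dim\mathcal F$. So this map is flat along that fibre.

Let $\mathcal I$ consist of the quadruples $(F,Y,v,K)$, where $(F,Y)\in\mathcal Y$, the tensor $v\in L(Y)$ is null and has rank $r$, and $K\in\XX$ contains the image of $v$. The null tensors in the spaces $L(Y)$ form a locally trivial fibration over $\mathcal Y$, since the components $v_a$ are chosen independently of each other. Having rank $r$ is an open condition, and forgetting $K$ is a smooth map. Hence $\mathcal I\to\mathcal F$ is flat along its fibre $\mathcal I^\circ$ over $F^\circ$.

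If the proposition fails, then for some choice of the sets $I_a$ a component of $\mathcal I^\circ$ dominates $\XX$. At a generic point $\xi$ of this component the fibre of $\mathcal I\to\mathcal F\times\XX$ has dimension
\[
\dim_\xi\mathcal I^\circ-\dim\XX=\dim_\xi\mathcal I-\dim(\mathcal F\times\XX).
\]
Therefore $\mathcal I$ dominates $\mathcal F\times\XX$, and $H(V)\neq0$ for generic flags and generic $K$. But for generic flags $V$ is good by Remark~\ref{horn}. This contradicts Proposition~\ref{vanishing}.
\end{proof}

\section{Construction of invariants}\label{sec:construction}

Throughout this section the flags are given by \eqref{osc}, and $L$ is the Lagrangian subspace chosen in Section~\ref{sec:isotropic}. Put $H_K=L\cap(V\otimes K)$. Let $\XX^\circ\subseteq\XX$ be the open set on which $\dim H_K$ takes its least value $h$. By \eqref{parity} the number $h$ is even.

\subsection{Auxiliary facts about quasi-polynomials and pseudodifferential operators}

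Let $T$ be the operator on $U$ which acts on $U_a$ as the scalar $z_a$. An element of $V\otimes U=U[p]/(p^N)$ has a unique representative of the form $u(p)=e^{Tp}y(p)$, where $y$ is a polynomial of degree less than $N$. We identify the element with this entire function.

For a basis vector $e=e^a_x$ put $d(e)=\dim V_a^{>x}-N/2$ if $x\neq0$, and $d(e)=0$ if $x=0$. Then $|d(e)|\leq N/2$ and $d(e^a_{-x})=-d(e^a_x)$. Denote by $y_e$ the coordinates of $y$. We have
\begin{equation}\label{degrees}
\begin{aligned}
u\in L(V)&\iff\deg y_e<d(e)+n\ \text{ for all }e,\\
u\in L(V)^\perp&\iff\deg y_e\leq d(e)+n\ \text{ for all }e.
\end{aligned}
\end{equation}
Equality $\deg y_e=d(e)+n$ is possible only for $x=0$. Furthermore, $u\in V\otimes K$ if and only if the Taylor series of $u$ at zero lies in the lattice
\[
\Lambda_K=K[[p]]+p^NU[[p]].
\]

Let $\DD$ be the skew field of formal pseudodifferential operators $\sum_{k\geq k_0}c_k\partial^{-k}$, where $\partial=d/dp$ and $c_k\in\CC((p-1))$. Multiplication is determined by the rule $\partial^{-1}c=\sum_{k\geq0}(-1)^kc^{(k)}\partial^{-k-1}$. For a nonzero operator take the least $k$ with $c_k\neq0$, and write $c_k=\gamma(p-1)^l+\dots$ with $\gamma\neq0$. Define $\val=(k,l)$ and $\lc=\gamma$. Then $\val$ is a valuation with values in the lexicographically ordered group $\ZZ^2$, and $\lc$ is multiplicative.

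Regard $u\in V\otimes U$ as a column of functions, and let $u^\flat$ be the row $\xi\mapsto p^{-N}(u(-p),\xi)$. Define
\[
P(u,v)=u^\flat\,\partial^{-1}\,v\in\DD .
\]
This is a bilinear map on $V\otimes U$. It is $B$-invariant, because $B$ commutes with $T$.

\begin{lemma}\label{Pnull}
If $u\in H_K$ and $P(u,u)=0$, then $u$ is a null tensor in $H(V)$.
\end{lemma}
\begin{proof}
We have $(u(-p),u^{(k)}(p))=0$ for all $k$. Hence
\[
(u(-p),u(q))=\sum_ae^{z_a(q-p)}\big(y_a(-p),y_a(q)\big)
\]
vanishes identically in $p$ and $q$. As the $z_a$ are distinct, every summand vanishes. So the coefficients of each $y_a$ span an isotropic subspace, and $u$ is null. If $\lambda^a$ is spinorial, the coefficient of $p^n$ in $y_a$ lies in the span of the $e^a_x$ with $x\leq0$. Being isotropic, it does not involve $e^a_0$. Thus $u\in L(V)$.
\end{proof}

\subsection{The rank one identity}

\begin{stmt}\label{identity}
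For $K\in\XX^\circ$ and all $u,v\in H_K$ we have
\begin{equation}\label{rankone}
P(u,u)P(v,v)=P(u,v)^2,\qquad P(u,u)P(v,u)=P(u,v)P(u,u).
\end{equation}
\end{stmt}

For the proof consider the $\End(U)$-valued function
\[
\Phi(p)=uv^\flat-vu^\flat .
\]
It satisfies $\Phi(-p)=\Phi(p)^t$, where the transpose is taken with respect to the form on $U$. It can be written as $e^{Tp}\varphi e^{-Tp}$ with $\varphi$ a Laurent polynomial. Since $(\Lambda_K,\Lambda_K)\subseteq p^N\CC[[p]]$, it preserves $\Lambda_K$.

\begin{lemma}\label{primitive}
There is a unique Laurent polynomial $\psi$, whose diagonal blocks $U_a\to U_a$ have no constant term, such that $\Psi=e^{Tp}\psi e^{-Tp}$ satisfies $\partial_p\Psi=\Phi$. Let $\Psi_0$ be the constant term of the Laurent series of $\Psi$ at zero. Then
\begin{enumerate}
\item[(a)] $\Psi(-p)=-\Psi(p)^t$, and in particular $\Psi_0\in\so(U)$;
\item[(b)] $\Psi-\Psi_0$ preserves $\Lambda_K$;
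\item[(c)] the entry of $\psi$ in row $e$ and column $e'$ has degree less than $d(e)-d(e')$.
\end{enumerate}
\end{lemma}
\begin{proof}
The spaces $H_K$ form a vector bundle over $\XX^\circ$. So for $X\in\so(U)$ there is $\dot u\in L$ with $\dot u-Xu\in V\otimes K$. Pairing with $v$ in $V\otimes U$ we get $(Xu,v)=0$. Therefore
\[
\tr(X\Res\Phi)=(Xu,v)-(Xv,u)=0.
\]
As $\Res\Phi\in\so(U)$, it follows that $\Res\Phi=0$.

Consider a function $e^{zp}f(p)$ with zero residue, where $f$ is a Laurent polynomial. Integration by parts shows that it has a primitive $e^{zp}f_1(p)$ of the same form. For $z\neq0$ this primitive is unique and $\deg f_1=\deg f$. For $z=0$ we integrate term by term, and $\deg f_1=\deg f+1$. This defines $\psi$. Property (a) follows from uniqueness. In a basis of $U$ adapted to $K$, preserving $\Lambda_K$ amounts to lower bounds on the orders of the entries at zero. Termwise integration raises these orders, and (b) follows.

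By \eqref{degrees} the entry of $\varphi$ in row $e=e^a_x$ and column $e'=e^{a'}_{x'}$ has degree at most $d(e)-d(e')-1$, and the inequality is strict unless $x=x'=0$. This gives (c) except for $e=e'=e^a_0$. In that case the entry has degree at most $-2$, because its residue vanishes.
\end{proof}

\begin{lemma}\label{polynomial}
The solution of the problem $\partial_pf=\tau f\Phi$, $f(1)=\Id$, is a polynomial in $\tau$.
\end{lemma}
\begin{proof}
The triples $(K,u,v)$ with $K\in\XX^\circ$ and $u,v\in H_K$ form a smooth variety. We claim that
\[
\dot K=\Psi_0K,\qquad\dot u=\Psi u,\qquad\dot v=\Psi v
\]
is a vector field on it. Indeed, $\Psi u-\Psi_0u\in\Lambda_K$ by (b). In particular, $\Psi u=e^{Tp}\psi y$ has no pole, so $\psi y$ is a polynomial. By (c) and \eqref{degrees} we have $\Psi u\in L(V)\subseteq L$. The same holds for $v$, and these are precisely the conditions of tangency. The field is algebraic, as $\psi$ depends linearly on $\varphi$.

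Let $(K_\tau,u_\tau,v_\tau)$ be its integral curve through $(K,u,v)$, defined for small complex $\tau$. Let $\Phi_\tau$, $\Psi_\tau$, $\psi_\tau$ be the corresponding functions. For $p\neq0$ define $g=g_\tau(p)$ by
\[
\partial_\tau g=\Psi_\tau g,\qquad g_0=\Id .
\]
Then $u_\tau=gu$ and $v_\tau=gv$, and $g(-p)^tg(p)=\Id$ by (a). Hence $\Phi_\tau=g\Phi g^{-1}$. We obtain $\partial_\tau(g^{-1}\partial_pg)=g^{-1}\Phi_\tau g=\Phi$, that is,
\begin{equation}\label{ode}
\partial_pg=\tau g\Phi .
\end{equation}

Let us estimate the growth of $g$. The function $\gamma=e^{-Tp}ge^{Tp}$ satisfies $\partial_\tau\gamma=\psi_\tau\gamma$. By (c), in the basis $|p|^{d(e)}e$ the matrix $\psi_\tau$ is bounded as $p\to\infty$, locally uniformly in $\tau$. So $\gamma$ is bounded in this basis, and in the original basis $\gamma=O(|p|^N)$.

Next define $k_\tau\in\SO(U)$ by $\partial_\tau k=(\Psi_\tau)_0\,k$ and $k_0=\Id$. Then $K_\tau=k_\tau K$. The function $k^{-1}g$ satisfies a linear differential equation in $\tau$ with coefficient $k^{-1}(\Psi_\tau-(\Psi_\tau)_0)k$. By (b) this coefficient preserves $\Lambda_K$, so it is holomorphic at $p=0$ in a polynomial basis of that lattice. The same is then true of $k^{-1}g$. Hence $g$ and $\gamma$ have poles of order at most $N$ at zero.

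Thus $\gamma$ is a Laurent polynomial in $p$ with exponents between $-N$ and $N$. The entries of $g_\tau$ lie in the finite-dimensional space $\mathcal E$ spanned by the functions $p^ie^{(z_a-z_{a'})p}$ with $|i|\leq N$. By \eqref{ode} we have $f=g_\tau(1)^{-1}g_\tau(p)$, so the entries of $f$ lie in $\mathcal E$ too. Write $f=\sum\tau^if_i$. The entries of $f_i$ belong to $\mathcal E$. They vanish to order at least $i$ at $p=1$, since $\partial_pf_i=f_{i-1}\Phi$ and $f_i(1)=0$ for $i\geq1$. Nonzero elements of $\mathcal E$ have bounded order of vanishing at $p=1$, so $f_i=0$ for large $i$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{identity}]
The function $\det f=\exp(\tau\int_1^p\tr\Phi)$ is a polynomial in $\tau$, so it equals $1$. Hence $f^{-1}$ is a polynomial in $\tau$ as well. In the ring of matrices over $\DD[[\tau]]$ we have $\partial+\tau\Phi=f^{-1}\partial f$. Therefore
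\[
\sum_{i\geq0}(-\tau)^i(\partial^{-1}\Phi)^i\partial^{-1}=f^{-1}\partial^{-1}f
\]
is a polynomial in $\tau$, and the matrix $\partial^{-1}\Phi$ is nilpotent.

Let $A$ be the matrix with columns $u,v$, let $A^\flat$ be the matrix with rows $u^\flat,v^\flat$, and let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\Phi=AJA^\flat$. Put $\Pi=A^\flat\partial^{-1}A$. Since $(\partial^{-1}A)(JA^\flat)$ is nilpotent, so is $(JA^\flat)(\partial^{-1}A)=J\Pi$. A nilpotent $2\times2$ matrix over a skew field has zero square, so $\Pi J\Pi=0$. The first row of this equality is \eqref{rankone}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

\begin{proof}
Necessity is Proposition~\ref{necessity}. Assume (i), (ii) and (iii). By Lemma~\ref{criterion} it suffices to find a $B$-eigenvector of weight $\chi$ in $\MM^*$. By the Borel--Weil theorem, $\MM^*$ is the space of sections of the line bundle $\mathcal N$ on $\XX$ whose fibre at $K$ is dual to $\CC s_{V\otimes K}$.

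\textit{Step 1: a basis of $H_K$.} Let $\FF=\CC(\XX)$ and let $H_\FF$ be the generic fibre of the bundle with fibres $H_K$. We extend $P$, $\val$ and $\lc$ to coefficients in $\FF$. The identities \eqref{rankone} hold in $H_\FF$. By Proposition~\ref{nonull} and Lemma~\ref{Pnull}, $P(u,u)\neq0$ for every nonzero $u\in H_\FF$. The values of $P$ span a finite-dimensional space, so the valuations of the nonzero elements of this space form a finite set $\Sigma\subset\ZZ^2$.

Suppose that $u,v\in H_\FF$ are linearly independent and $\val P(u,u)=\val P(v,v)=\nu$. By \eqref{rankone}, $P(u,v)$ and $P(v,u)$ also have valuation $\nu$. They have the same leading coefficient $\beta$, and $\beta^2=\lc P(u,u)\lc P(v,v)$. So the vector $v'=v-\beta u/\lc P(u,u)$ satisfies $\val P(v',v')>\nu$. After finitely many such replacements we get a basis $u_1,\dots,u_h$ of $H_\FF$ for which the valuations $\nu_i=\val P(u_i,u_i)$ satisfy $\nu_1<\dots<\nu_h$. Put $c_{ij}=\lc P(u_i,u_j)\in\FF^*$. By \eqref{rankone},
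\begin{equation}\label{leading}
\val P(u_i,u_j)=(\nu_i+\nu_j)/2,\qquad c_{ij}^2=c_{ii}c_{jj}.
\end{equation}

\textit{Step 2: a coefficient of the discriminant.} For $\nu=(k,l)\in\Sigma$ let $P_\nu$ be the coefficient of $(p-1)^l\partial^{-k}$ in $P$. It is a $B$-invariant bilinear form on $V\otimes U$. Take indeterminates $t_\nu$ and put $Q=\sum_{\nu\in\Sigma}t_\nu P_\nu$. There is a $B$-invariant quadratic form $D$ on $\bigwedge^h(V\otimes U)$ such that $D(w_1\wedge\dots\wedge w_h)$ is the coefficient of $t_{\nu_1}\cdots t_{\nu_h}$ in $\det\big(Q(w_i,w_j)\big)$.

Let us evaluate $D$ on $u_1\wedge\dots\wedge u_h$. A nonzero contribution comes from a permutation $\pi$ and a rearrangement $\eta_1,\dots,\eta_h$ of $\nu_1,\dots,\nu_h$ with $\eta_i\geq(\nu_i+\nu_{\pi(i)})/2$ for all $i$. Summing over $i$ we see that all these inequalities are equalities. The least value $\nu_1$ is such an average only for $i=\pi(i)=1$. Continuing with $\nu_2,\nu_3,\dots$ we find that $\pi$ is the identity. Since $h$ is even, \eqref{leading} gives
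\begin{equation}\label{square}
D(u_1\wedge\dots\wedge u_h)=c_{11}c_{22}\cdots c_{hh}=(c_{12}c_{34}\cdots c_{h-1,h})^2\neq0 .
\end{equation}
For $h=0$ the products are empty, and $D$ is the square of the coordinate on $\bigwedge^0=\CC$.

\textit{Step 3: extraction of the square root.} Antisymmetrising $\langle s,w_1\cdots w_hs_L\rangle$ in $w_1,\dots,w_h$ we obtain a linear map $C\colon S\to\bigwedge^h(V\otimes U)$, which is a $B$-eigenvector of weight $\chi$ in the space of such maps. By \eqref{pure}, for $K\in\XX^\circ$ the vector $C(s_{V\otimes K})$ spans $\bigwedge^hH_K$. Thus $D\circ C$ defines a regular section of $\mathcal N^{\otimes2}$ which is a $B$-eigenvector of weight $2\chi$. By \eqref{square} it is nonzero and it is the square of a rational section $\theta$ of $\mathcal N$. Since $\XX$ is smooth, $\theta$ is regular. Since $B$ is connected, $\theta$ is a $B$-eigenvector of weight $\chi$.
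\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{saturation}]
Condition (i) holds by assumption, (ii) is homogeneous, and (iii) is vacuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{algorithm}]
By \cite{Kl} and \cite{KT}, condition (ii) holds if and only if there are Hermitian matrices $A_a$ with spectra $\hat\lambda^a$ and zero sum. By Fulton's theorem on majorised sums \cite{Fu}, the inequalities of (iii) hold if and only if there are Hermitian matrices $A_a$ with spectra $\check\lambda^a$ and $A_1+A_2+A_3\leq-\Id$. This means that $A_1+A_2$ can have a spectrum $\gamma_1\geq\dots\geq\gamma_N$ with $\gamma_i\leq-1-\check\lambda^3_{N+1-i}$ for all $i$. The triples of spectra of $A_1$, $A_2$ and $A_1+A_2$ are the boundary values of real hives \cite{KT}, and hives are defined by $O(N^2)$ linear inequalities in $O(N^2)$ variables. So both conditions are linear programs of polynomial size.
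\end{proof}

\begin{proof}[Proof of Corollary~\ref{symplectic}]
The invariant yields three Hermitian matrices of size $2n$ with zero sum and with spectra $\pm\lambda_i$, $\pm\mu_i$, $\pm\nu_i$. Bordering them by zeros we see that $(\lambda,\mu,\nu)$ satisfies (ii). So does $(\sigma,0,\sigma)$, where $\sigma=(\frac12,\dots,\frac12)$. By Theorem~\ref{main} the $\Spin_{2n+1}$-module $V(\lambda+\sigma)\otimes V(\mu)$ contains $V(\nu+\sigma)$.

The root systems $B_n$ and $C_n$ have the same Weyl group, and $\rho_C=\rho_B+\sigma$. Denote by $\Delta_\xi$ the alternating sum of the monomials $x^{w\xi}$ over this group. By the Weyl character formula, $\Delta_{\nu+\rho_C}$ occurs in $\Delta_{\lambda+\rho_C}\cdot\Delta_{\mu+\rho_B}/\Delta_{\rho_B}$ with a positive coefficient. Multiplying numerator and denominator by $\prod(x_i^{1/2}+x_i^{-1/2})$ we get
\[
\frac{\Delta_{\mu+\rho_B}}{\Delta_{\rho_B}}=\sum_{\epsilon\in\{0,1\}^n}\frac{\Delta_{\mu-\epsilon+\rho_C}}{\Delta_{\rho_C}}.
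\]
A summand vanishes if $\mu-\epsilon$ is not dominant, and otherwise it is the character of the $\Sp_{2n}$-module $V(\mu-\epsilon)$. Hence for some $\epsilon$ the $\Sp_{2n}$-module $V(\lambda)\otimes V(\mu-\epsilon)$ contains $V(\nu)$.
\end{proof}

\end{document}
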